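\documentclass{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}

\title[]{Topological finiteness of non-collapsing four-manifolds\\ with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that closed four-manifolds with lower bounds on Ricci curvature and volume, and upper bounds on diameter and second Betti number, fall into finitely many homeomorphism types. Their Gromov--Hausdorff limits are locally contractible, and become topological manifolds after deleting finitely many points and multiplying by a line. An open four-manifold with nonnegative Ricci curvature and Euclidean volume growth has finite topological type if and only if its second Betti number is finite.
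\end{abstract}

\maketitle

\section*{Introduction}

Closed $n$-manifolds with lower bounds on sectional curvature and volume and an upper bound on diameter have finitely many homeomorphism types, and their limit spaces are locally contractible \cite{GPW,Per1}. In dimension three, a lower bound on Ricci curvature is enough \cite{Zh,ST}. In higher dimensions the fundamental group remains under control. Anderson showed that finitely many fundamental groups occur \cite{An}. Following work of Sormani and Wei \cite{SW}, Pan and Wei proved that the limit spaces are semi-locally simply connected \cite{PW}, and Wang removed the volume assumption from this result \cite{Wa}.

Beyond the fundamental group, both conclusions fail already in dimension four. Perelman constructed non-collapsing metrics of positive Ricci curvature and bounded diameter on connected sums of arbitrarily many copies of $\mathbb{CP}^2$ \cite{Per3}. Menguy constructed a non-collapsing limit space of locally infinite topological type \cite{Men}. In these examples the second Betti number tends to infinity. Our main result says that in dimension four this is the only way for finiteness to fail.

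\begin{thmA}
Given $D,v,b>0$, there are only finitely many homeomorphism types among closed Riemannian $4$-manifolds $M$ with
$$\Ric_M\ge -3,\quad \diam(M)\le D,\quad \vol(M)\ge v,\quad b_2(M)\le b.$$
\end{thmA}

The earlier finiteness theorems for Ricci curvature in dimension four bound the curvature from above in some sense. Cheeger and Naber assume $|\Ric|\le 3$ \cite{CN}, and Jiang and Wei assume an $L^2$ bound on $\Ric$ in addition to the lower bound \cite{JW}. Both obtain finitely many diffeomorphism types. Theorem A replaces these analytic hypotheses by a topological one, which is clearly necessary. It is not a formal consequence of Anderson's theorem, since even one homotopy type may contain infinitely many closed topological $4$-manifolds \cite{BDK}.

We also describe the limit spaces. Bru\`e, Pigati and Semola proved that at each point $x$ of a four-dimensional non-collapsing limit space, the cross sections of all tangent cones are homeomorphic to one spherical space form $Z_x$ \cite{BPS}. By Menguy's example, $Z_x$ does not in general determine the local topology at $x$.

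\begin{thmB}
Let $X$ be the Gromov--Hausdorff limit of a sequence of manifolds satisfying the bounds in Theorem A. Then\\
(1) $X$ is locally contractible, and $H_k(X,X-\{x\})\cong \widetilde H_{k-1}(Z_x)$ for all $x$ and $k$;\\
(2) the set $F_0=\{x\in X\mid H_1(Z_x)\neq0\}$ is finite;\\
(3) $(X-F_0)\times\R$ is a topological manifold.
\end{thmB}

Theorem B applies, for instance, to every non-collapsing limit of metrics with bounded diameter and $\Ric\ge-3$ on a fixed closed $4$-manifold. Cheeger and Colding conjectured that non-collapsing limit spaces are manifolds away from a set of codimension four \cite[Conjecture 0.7]{CC2}. For limits as above, (2) and (3) give this up to a factor of $\R$. The set $F_0$ contains no point of volume density larger than $1/2$. This is the threshold that Pan and Wei found for the local fundamental group, and the Eguchi--Hanson metric shows that it cannot be lowered.

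We explain the main difficulties. Under an upper curvature bound, a region that is close to an annulus in a cone is smoothly close to it. Here the cone may have singularities of codimension two, and topology may concentrate along them at arbitrarily small scales. Concentration of $H_2(\,\cdot\,;\Q)$ is detected by the intersection form, so a bound on $b_2$ confines it to finitely many places. Torsion is harder. Manifolds with our bounds can contain arbitrarily short non-contractible loops \cite{Ot}, and a small rational homology ball carrying such a loop is invisible to $b_2$. Topology alone does not limit the number of these balls. For example, the $4$-sphere contains any number of disjoint tubular neighborhoods of $\mathbb{RP}^2$.

The central step, Theorem \ref{annulus}, shows that Ricci curvature excludes this. If the intersection form vanishes on a conical annulus, then all small balls in it are contractible in balls of comparable size. In Section \ref{sec_loops} we study short loops through local covers, as in \cite{An,PW}. We show that they are contractible if the cross section is simply connected, and that otherwise they are detected by homology. In Section \ref{sec_contract}, duality converts a torsion class in a small ball into a flat line bundle on the complement of that ball. A gradient estimate for a harmonic section then shows that the bundle is trivial near the ball. This is a local analogue of the splitting of a covering space with two ends.

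With local contractibility in hand, we prove Theorem B in Section \ref{sec_limit}. In Section \ref{sec_neck}, controlled topology shows that conical necks are products, however long they are. In Section \ref{sec_finite} we prove Theorem A by a double induction on the volume density and the rank of the intersection form. Inductions on the density alone appear in \cite{CN,PW}.

The same argument gives a global statement.

\begin{thmC}
Let $M$ be a complete $4$-manifold with $\Ric\ge0$ and $\vol(B_r(p))\ge vr^4$ for all $r>0$, where $v>0$. Then $M$ is homeomorphic to the interior of a compact topological manifold if and only if $b_2(M)<\infty$. In that case its end is homeomorphic to $Z\times[0,\infty)$ for a spherical space form $Z$. For given $v$ and $b$, the manifolds with $b_2(M)\le b$ have finitely many homeomorphism types.
\end{thmC}

The closest earlier results are due to Huang and Huang, who described the fundamental groups of these manifolds \cite{HH}, and to An and Yoon, who proved that the contractible ones are homeomorphic to $\R^4$ \cite{AY}. We use neither result, and we do not recover the second. We also do not prove finiteness of diffeomorphism types, or that the factor $\R$ in Theorem B can be removed.

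\tableofcontents

\section{Conical scales and controlled maps}\label{sec_pre}

We write $B_r(x)$ for an open ball and $A_{a,b}(x)$ for the annulus $\{a<d(x,\cdot)<b\}$. The space $\lambda M$ is $M$ with distances multiplied by $\lambda$, and $s_i\ll t_i$ means $s_i/t_i\to0$. Homology has integer coefficients unless stated otherwise.

Fix $v>0$. Let $\cN$ be the class of complete connected $4$-manifolds with
$$\Ric\ge-3,\qquad \vol(B_r(x))\ge vr^4\ \text{ for all } x \text{ and all } r\le1.$$
If $M\in\cN$ and $\lambda\ge1$, then $\lambda M\in\cN$. By relative volume comparison, the manifolds in Theorem A belong to $\cN$ after changing $v$. The notation $M_i\to X$ means pointed Gromov--Hausdorff convergence of manifolds in $\cN$, realized in a common metric space. For $x\in X$, we denote by $x_i\in M_i$ points converging to $x$. The volume ratio
$$\Theta(x,r)=\vol(B_r(x))/\vol(B^4_r(-1))$$
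is non-increasing in $r$. On $X$ we define it with Hausdorff measure, and call $\omega(x)=\lim_{r\to0}\Theta(x,r)$ the density.

Let $\cZ$ be the set of spaces $Z$ of diameter at most $\pi$ such that the cone $(C(Z),o)$ is a limit of $(\lambda_iM_i,x_i)$, with $M_i\in\cN$ and $\lambda_i\to\infty$. This set is compact. We use the following results.

\smallskip
\noindent(R1) \cite{CC1,CC2,CC3}. Volume converges along $M_i\to X$. Tangent cones of $X$ are cones $C(Z)$ with $Z\in\cZ$, and none is a half-space. The space $X$ is a topological manifold away from a closed set of Hausdorff dimension at most two. Two points outside a closed set of vanishing $\mathcal H^3$-measure can be joined outside that set by curves of length arbitrarily close to their distance. These results are local, so they also apply to limits of covering spaces of balls.

\smallskip
\noindent(R2) \cite[Theorems 1.1, 1.6, 1.11 and Remark 1.12]{BPS}. Every $Z\in\cZ$ is a topological $3$-manifold covered by $S^3$, hence homeomorphic to a spherical space form. If $C(Z)=\R\times C(S)$, then $S$ is homeomorphic to $S^2$. If $Z_j\to Z$ in $\cZ$, then for large $j$ there are homeomorphisms $Z\to Z_j$ that are $o(1)$-approximations. The cross sections of all tangent cones at $x\in X$ are homeomorphic to one manifold $Z_x$.

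\smallskip
\noindent(R3) \cite{BBP}. There is $r_0(v)>0$ such that all balls of radius $r_0$ in manifolds of $\cN$ are orientable.

\smallskip
Put $\Gamma_x=\pi_1(Z_x)$. If $C(Z)$ splits off a line, then $Z$ is the suspension of a connected space, so it is simply connected. In particular $\Gamma_x$ is trivial at every point $x\ne o$ of a cone $C(Z)$ with $Z\in\cZ$. Volume comparison on the universal cover of a cross section \cite{MW} gives $\omega(x)\le1/|\Gamma_x|$.

\begin{defn}
Let $x\in M$ and $r,\delta>0$. The pair $(x,r)$ is \textit{$\delta$-conical} if $(\delta/r)M\in\cN$ and $r^{-1}B_{r/\delta}(x)$ is $\delta$-close, as a pointed space, to $B_{1/\delta}(o)\subset C(Z)$ for some $Z\in\cZ$. A sequence $(x_i,r_i)$ is \textit{conical} if its terms are $\delta_i$-conical with $\delta_i\to0$.
\end{defn}

This notion is scale invariant. Its first condition is automatic if $M\in\cN$ and $r\le\delta$. For a conical sequence we tacitly pass to a subsequence such that $(r_i^{-1}M_i,x_i)$ converges to a cone $(C(Z),o)$. By (R3), the balls $B_{Rr_i}(x_i)$ are orientable for each $R$ and all large $i$.

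\begin{lem}\label{conical}
Let $M\in\cN$.\\
(1) For each $\delta>0$ there is $\eta>0$ such that $(x,r)$ is $\delta$-conical whenever $r\le\eta$ and $\Theta(x,\eta r)-\Theta(x,r/\eta)\le2\eta$. Consequently, if $x_i\in M_i\in\cN$ and $t_i\ll u_i\to0$, there is a conical sequence $(x_i,t_i')$ with $t_i\le t_i'\le u_i$.\\
(2) There is $\delta_0>0$ such that a $\delta_0$-conical pair determines the homeomorphism type of $Z$, called its type. If $(x,r)$ and $(x,r')$ are $\delta_0$-conical and $r\le r'\le2r$, they have the same type.\\
(3) After decreasing $\delta_0$, there is $\gamma>0$ with the following property. If $r\le\delta_0$, the pair $(x,r)$ is $\delta_0$-conical, and its type is not simply connected, then
$$\Theta(z,\gamma r)\ge\Theta(x,r)+\gamma\quad\text{whenever } d(x,z)=r.$$
\end{lem}

\begin{proof}
The first part of (1) is the theorem that almost volume cones are almost metric cones \cite{CC1}. The second part follows from the monotonicity of $\Theta$ and the pigeonhole principle. Part (2) follows from (R2) and the compactness of $\cZ$.

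Suppose that (3) fails for a sequence with $\delta_0,\gamma\to0$. In the limit we get a cone $C(Z)$, with $Z$ not simply connected, and a point $z\neq o$ with $\omega(z)\le\omega(o)$. The volume ratio at $z$ decreases from $\omega(z)$ to $\omega(o)$, so it is constant. Thus $z$ is a second vertex and $C(Z)$ splits off a line. This is a contradiction.
\end{proof}

We next recall how maps are moved between nearby spaces. Let $Y_i\to Y$ be a convergent sequence of proper length spaces, all of bounded dimension, and let $U\subset Y$ be open. The sequence is \textit{uniformly $LC^k$ over $U$} if for all $y\in U$ and $R>0$ there is $s>0$ such that, for all large $i$, every map $S^j\to B_s(y_i)$ with $j\le k$ is null-homotopic in $B_R(y_i)$. By \cite{Per2}, a sequence $M_i\to X$ is uniformly $LC^k$, for every $k$, near each point of density one.

A map $f:V\to Y$ is a \textit{$\delta$-equivalence over $U$} if it is proper over $U$ and there is $g:U\to V$ with the following property. The maps $fg$ and $gf|_{f^{-1}(U)}$ are homotopic to the inclusions, by homotopies whose tracks, measured in $Y$, have diameter less than $\delta$.

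\begin{lem}[\cite{Pet}; compare {\cite[Section 1]{PW}}]\label{transfer}
Suppose that $Y_i\to Y$ is uniformly $LC^k$ over $U$, and let $K\subset U$ be compact.\\
(1) For each $\epsilon>0$ there is $\delta>0$ such that the following holds for all large $i$. Let $f:P\to Y$ be a map of a finite complex of dimension at most $k+1$, and let $L$ be a subcomplex with $f(P-L)\subset K$. Then every map $L\to Y_i$ that is $\delta$-close to $f$ extends to a map $P\to Y_i$ that is $\epsilon$-close to $f$. Likewise, maps into $Y_i$ can be approximated by maps into $Y$ over any open set on which $Y$ is $LC^k$.\\
(2) If the hypothesis holds for every $k$, then $U$ is an ANR. Moreover, near $K$ there are maps from $Y_i$ to $Y$ that move points by $o(1)$ and are $o(1)$-equivalences over a neighborhood of $K$. If the balls $B_t$ of $Y_i$ over $U$ are contractible in $B_{Ct}$ for $t\le r$, then in $U$ all spheres in $B_t$ are null-homotopic in $B_{2Ct}$ for $t\le r/2$, away from the frontier of $U$.
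\end{lem}

The proofs subdivide and fill in one small simplex at a time, so they only involve a neighborhood of $K$. The next theorem is the local form of the argument in \cite{GPW,FW}.

\begin{thm}\label{stability}
Let $Y$ be a locally compact metric ANR such that $Y\times\R$ is a topological $5$-manifold. Let $K\subset U\subset Y$, with $K$ compact and $U$ open, and let $\epsilon>0$. There is $\delta>0$ such that the following holds. If $V,V'$ are $4$-manifolds without boundary and $f:V\to Y$, $f':V'\to Y$ are $\delta$-equivalences over $U$, then a neighborhood of $f^{-1}(K)$ has a topological embedding $g$ into $V'$ with $d(f'g,f)<\epsilon$.
\end{thm}

\begin{proof}
We use two theorems of controlled topology, in their forms over a compact subset. The first is the $\alpha$-approximation theorem \cite{CF}. A $\delta$-equivalence between manifolds of dimension at least five, over a neighborhood of a compact set, is close to a homeomorphism over that set. The second is Quinn's thin $h$-cobordism theorem \cite{Q1}, \cite[Theorem 7.2A]{FQ}. A five-dimensional cobordism over a locally $1$-connected space, which is a $(\delta,h)$-cobordism and $(\delta,1)$-connected over a neighborhood of a compact set, has a small topological product structure over that set. In both theorems, $\delta$ depends only on the control space, the subsets, and the precision required.

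Choose compact sets $K\Subset K_1\Subset K_2\subset U$. Apply the first theorem to $f\times\mathrm{id}$ and $f'\times\mathrm{id}$, which map to the $5$-manifold $Y\times S^1$. We obtain a neighborhood $V_0$ of $f^{-1}(K_2)$ and an embedding $V_0\times S^1\to V'\times S^1$ that almost commutes with these maps. It lifts to an embedding $e:V_0\times\R\to V'\times\R$ that changes the last coordinate by less than $1/2$. Over $K_1$, the region between $e(V_0\times\{0\})$ and $V'\times\{1\}$ is a controlled $h$-cobordism, because both hypersurfaces have long product neighborhoods. It is controlled $1$-connected because $f'$ is a $\delta$-equivalence. The control tends to zero with $\delta$. The product structure from the second theorem gives $g$.
\end{proof}

Finally, for an orientable open set $U$ in a $4$-manifold, let $q(U)$ be the rank of the intersection form on $H_2(U;\Q)$. It is monotone under inclusion and superadditive on disjoint unions. Let $\cN(b)$ consist of those $M\in\cN$ for which $\sum q(U_j)\le b$ for every family of disjoint orientable open subsets $U_j$. An orientable $M\in\cN$ belongs to $\cN(b_2(M))$.

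If $M$ is as in Theorem A and is not orientable, its orientable double cover $\bar M$ satisfies
$$b_2(\bar M)=2\chi(M)-2+2b_1(\bar M)\le 2b+C(D),$$
by the Gromov--Gallot bound on $b_1$. Hence the manifolds in Theorem A lie in $\cN(b')$ for some $b'$.

\section{Short loops}\label{sec_loops}

A sequence of loops based at $y_i\in M_i$ is \textit{short} if their lengths tend to zero. Recall that every loop in $B_s(y_i)$ is freely homotopic, within that ball, to a product of loops at $y_i$ of length at most $3s$. We also use Anderson's volume count \cite{An}. For $R\le1$, in the universal cover of $B_R(y_i)$,
\begin{equation}\label{count}
\text{at most $N(v)$ deck transformations move a lift of $y_i$ by at most $R/8$.}
\end{equation}

For tangent cones that split off a line, results of the following kind appear in \cite{BPS,HH}. The use of a slice that bounds goes back to \cite{CN}.

\begin{lem}\label{short}
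Let $M_i\to X$, $y\in X$ and $R>0$. Suppose that a short sequence of loops at $y_i$ is non-contractible in $B_R(y_i)$. Then $\Gamma_y$ is nontrivial. Moreover, after passing to a subsequence, there are $r>0$ and a short sequence of loops at $y_i$ that are not null-homologous in $B_r(y_i)$.
\end{lem}

\begin{proof}
Choose a tangent cone $C=\R^k\times C(S)$ at $y$ with $k$ as large as possible, and let $\Sigma=\R^k\times\{o\}$. By (R1), $k\ne3$. We show by downward induction on $k$ that the hypothesis is impossible if $k\ge1$, and that the conclusion holds if $k=0$.

We may assume $R\le1$. By \eqref{count}, after passing to a subsequence, there are $\epsilon_i\to0$ and $c\in(0,R/8)$ such that every deck transformation of the universal cover of $B_R(y_i)$ moves a fixed lift $\hat y_i$ by at most $\epsilon_i$ or by at least $c$. Those of the first kind form a nontrivial group of bounded order, and we may identify these groups with one finite group $G$. For $r=c/4$ we obtain a connected $G$-cover of $B_r(y_i)$, in which every element of $G$ is the monodromy of a short loop.

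Choose $\lambda_i\to\infty$ so slowly that $\lambda_i\epsilon_i\to0$ and $(\lambda_iM_i,y_i)$ converges to $C$, and work in the rescaled metrics. A subsequence of the covers converges equivariantly to a space $\hat C$, on which $G$ acts fixing the base point, with $\hat C/G=C$ \cite{FY}. If $k=4$, volume convergence shows that the base point of $\hat C$ has density $|G|>1$, which is impossible.

Let $k\le2$. We claim that $G$ acts freely over $C-\Sigma$. Otherwise, at points $z_i$ converging to some $z\in C-\Sigma$, there is a short sequence of loops with nontrivial monodromy. These loops are non-contractible in $B_1(z_i)$. Since the tangent cones at $z$ split off $\R^{k+1}$, this contradicts the induction hypothesis.

The preimage of $\Sigma$ in $\hat C$ has vanishing $\mathcal H^3$-measure, so its complement is connected by (R1). We thus have a connected $G$-cover of $C-\Sigma\simeq S$. It is classified by a map $\psi:S\to BG$ that is onto on fundamental groups. If $k=1$, then $S\cong S^2$, which is a contradiction.

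In the remaining cases, $S$ is a closed orientable manifold of dimension $3-k$. We claim that
\begin{equation}\label{bound}
\psi_*[S]=0\quad\text{in } H_{3-k}(G).
\end{equation}
Let $(u,\rho,\zeta)\in\R^k\times(0,\infty)\times S$ be the coordinates on $C-\Sigma$, and let $Q=\{|u|\le2,\ 1/2\le\rho\le2\}$. Approximate $u$ and $\rho$ by smooth functions $u_i$ and $\rho_i$ on $B_{10}(y_i)$. Over $Q$, approximate $\zeta$ by a continuous map $\zeta_i$ to $S$. Since $G$ acts freely there, for large $i$ the $G$-cover over $Q$ is classified by $\psi\zeta_i$.

The map $(u_i,\rho_i,\zeta_i)$ has degree $\pm1$ over the interior of $Q$. Indeed, over a neighborhood of a point of density one, it has a right homotopy inverse with small homotopy, by \cite{Per2} and Lemma \ref{transfer}. Choose a generic value $(a,a')$ near $(0,1)$, and put $S_i=\{u_i=a,\ \rho_i=a'\}$. Then $\zeta_i:S_i\to S$ has degree $\pm1$. On the other hand, $S_i$ bounds the compact oriented manifold $\{u_i=a,\ \rho_i\le a'\}$, over which the $G$-cover extends. This proves \eqref{bound}.

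If $k=2$, then $S$ is a circle and $\psi_*[S]$ generates $H_1(G)=G$. So $G$ is trivial, a contradiction.

If $k=0$, then $G$ is a quotient of $\Gamma_y$, so $\Gamma_y$ is nontrivial. It remains to show that $G$ is not perfect, since a nontrivial character of $G$ then gives a class in $H^1(B_r(y_i);\R/\Z)$ that is nonzero on a short loop. Suppose that $G$ is perfect. Then $\Gamma_y$ is not solvable, so it is the product of the binary icosahedral group $I^*$ and a cyclic group of order prime to $30$ \cite{Wo}. Hence $G$ is $I^*$ or $A_5$, and the kernel of $\Gamma_y\to G$ has order prime to $5$. Therefore $H_3(\Gamma_y)\to H_3(G)$ is an isomorphism on $5$-primary parts. But $H_3(\Gamma_y)$ is cyclic of order $|\Gamma_y|$ and is generated by $[S]$. This contradicts \eqref{bound}.
\end{proof}

\begin{lem}\label{loops}
Let $(x_i,1)$ be a conical sequence with limit $C(Z)$, and let $0<a'<a<b<b'$. There is $L$ such that the following hold for all large $i$, with all balls and annuli centered at $x_i$.\\
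(1) Any two points of $A_{a,b}$ are joined in $A_{a',b'}$ by a path of length at most $L$.\\
(2) Every loop in $A_{a,b}$ is homotopic in $A_{a',b'}$ to a loop of length at most $L$, and its $|\pi_1(Z)|$-th power is contractible in $A_{a',b'}$.\\
(3) Every loop in $B_b$ is homotopic in $B_{b'}$ to a loop in $B_a$.
\end{lem}

\begin{proof}
Since $\Gamma_z$ is trivial for $z\ne o$, Lemma \ref{short} shows that the sequence is uniformly $LC^1$ over $C(Z)-\{o\}$. The cone itself is locally contractible. Statements (1) and (2) hold in the cone, where finitely many rectifiable loops represent all homotopy classes in an annulus. Approximating curves by broken geodesics and homotopies by Lemma \ref{transfer}(1) gives them in $M_i$.

For (3), approximate the loop by a loop in $C(Z)$, and deform the latter radially into $\bar B_{a/2}(o)$, keeping that ball fixed. Transfer this homotopy to $M_i$ by Lemma \ref{transfer}(1). In doing so, keep the original loop stationary on a subcomplex of $S^1$ that contains the preimage of $B_{a/4}$ and maps into $B_{a/3}$. The rest of the homotopy lies in a compact annulus, as the lemma requires.
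\end{proof}

\section{Intersection forms and local contractibility}\label{sec_contract}

In this section, balls and annuli are centered at $x_i$ unless another center is shown. We first treat a single conical scale.

\begin{lem}\label{duality}
Let $(x_i,1)$ be a conical sequence with limit $C(Z)$, and suppose that $q(B_R)=0$ for some $R>0$ and all $i$. Assume one of the following:\\
(a) $Z$ is simply connected;\\
(b) for all $0<a<b\le R$, the map $H_1(B_a)\to H_1(B_b)$ vanishes for large $i$.\\
Then, for all $0<a<b\le R$, the ball $B_a$ is contractible in $B_b$ for large $i$.
\end{lem}

\begin{proof}
By Lemma \ref{loops}(3) and a diagonal argument, every loop in $B_a$ is homotopic in $B_b$ to a product of short loops. Under either assumption, Lemma \ref{short} shows that these are contractible in $B_b$. Thus
\begin{equation}\label{pi1}
\pi_1(B_a)\to\pi_1(B_b)\ \text{ is trivial for all } 0<a<b\le R \text{ and large } i.
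\end{equation}

We show that $H_k(B_a)\to H_k(B_b)$ vanishes for $k=2,3$. Choose $a<a_1<a_2<a_3<b$ and a compact smooth domain $U$ with $\bar B_{a_1}\subset \mathrm{int}\, U$ and $U\subset B_{a_2}$. Suppose that $\alpha\in H_k(B_a)$ is nonzero in $H_k(U)$. Then some class in $H^k(U;\Q/\Z)$ is nonzero on $\alpha$. By Lefschetz duality, there is a relative $(4-k)$-cycle $T$ of $(U,\partial U)$, with coefficients in $\Q/\Z$, such that $\alpha\cdot T\ne0$.

The cycle $\partial T$ lies in $A_{a_1,a_2}$, and we claim that it bounds in $A_{a,a_3}$. For $k=3$ this follows from Lemma \ref{loops}(1). For $k=2$, Lemma \ref{loops}(2) shows that the image of $H_1(A_{a_1,a_2})\to H_1(A_{a,a_3})$ has finite exponent. So this map vanishes after tensoring with the divisible group $\Q/\Z$, and the claim follows.

Closing up $T$ in the annulus, which is disjoint from $B_a$, we obtain a class $\beta\in H_{4-k}(B_{a_3};\Q/\Z)$ with $\alpha\cdot\beta\neq0$. Now map $\beta$ to $B_b$, and use \eqref{pi1} and the universal coefficient theorem. If $k=3$, then $\beta$ becomes zero. If $k=2$, then it comes from $H_2(B_b)\otimes\Q/\Z$, while the intersection form on $H_2(B_b)$ vanishes. In both cases $\alpha\cdot\beta=0$, a contradiction.

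Finally we use the eventual Hurewicz theorem \cite[Theorem 0.8.3]{DV}. There is $m$ with the following property. If $U_0\subset\dots\subset U_m$ are connected and each inclusion is trivial on $\pi_1$, $H_2$ and $H_3$, then every map of a $3$-complex into $U_0$ is null-homotopic in $U_m$. Apply this to balls with radii between $a$ and $b$. Since the open $4$-manifold $B_a$ has the homotopy type of a $3$-complex, the lemma follows.
\end{proof}

To verify (b) when $Z$ is not simply connected, we use a much larger scale. The next lemma carries information from the larger scale to the smaller one.

\begin{lem}\label{flat}
Let $\rho_i\ll t_i\ll\epsilon_i\to0$, and suppose that $(x_i,1)$ and $(x_i,t_i)$ are conical sequences. Let $E_i$ be a flat Hermitian line bundle over $B_1-\bar B_{\rho_i}$ whose holonomy on $B_1-\bar B_{\epsilon_i}$ is trivial. Then, for large $i$, its holonomy on $A_{t_i/4,t_i/2}$ is trivial.
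\end{lem}

\begin{proof}
We drop the index $i$, write $d=d(x_i,\cdot)$, and denote by $C,c$ positive constants independent of $i$. We have $\Ric\ge-\kappa$ with $\kappa\to0$. We use the Poincar\'e inequality, the mean value inequality for subsolutions, and the Green's function bounds that follow from the Ricci and volume bounds \cite{Li}.

Choose compact smooth domains $K$ and $D$ with $\bar B_\rho\subset \mathrm{int}\,K$, $K\subset B_{2\rho}$ and $B_{9/10}\subset D\subset B_1$. Let $\sigma_0$ be a parallel unit section of $E$ over $B_1-\bar B_\epsilon$. Let $\sigma$ be the harmonic section over $D-K$ with $\sigma=0$ on $\partial K$ and $\sigma=\sigma_0$ on $\partial D$. Since $\Delta|\sigma|^2=2|\nabla\sigma|^2$, we have $|\sigma|\le1$. Comparing its energy with that of $\sigma_0$ cut off between radii $\epsilon$ and $2\epsilon$, we get
\begin{equation}\label{energy}
\int_{D-K}|\nabla\sigma|^2\le C\epsilon^2 .
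\end{equation}

Put $w=|\nabla\sigma|$. Locally $\sigma$ is a complex harmonic function, so Bochner's formula gives $\Delta w\ge-\kappa w$ weakly. The mean value and Caccioppoli inequalities, on balls of radius $d/4$, give $w\le C/d$ where $4\rho\le d\le1/2$. The mean value inequality and \eqref{energy} give $w\le C\epsilon$ where $d=1/2$.

Let $G$ be the Dirichlet Green's function of $D$. It satisfies $G(y,z)\le Cd(y,z)^{-2}$, and $G(x_i,\cdot)\ge cd^{-2}$ on $\bar B_{1/2}$. The function $\phi=\int_D G(\cdot,z)d(z)^{-1}dz$ solves $\Delta\phi=-1/d$, and $0\le\phi\le C$. For a suitable constant $C_1$, the function
$$w-C_1\big(\rho\, G(x_i,\cdot)+\epsilon+\kappa\phi\big)$$
is therefore subharmonic on $A_{4\rho,1/2}$ and nonpositive on its boundary. By the maximum principle,
\begin{equation}\label{gradient}
w\le C\big(\rho\, d^{-2}+\epsilon+\kappa\big)\quad\text{on } A_{4\rho,1/2}.
\end{equation}

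Extend $\sigma$ by zero over $K$. The function $1-|\sigma|$ vanishes on $\partial D$, so \eqref{energy} and the Poincar\'e inequality give $\int_D(1-|\sigma|)^2\le C\epsilon^2$. Hence $|\sigma(z')|\ge3/4$ at some point $z'\in A_{1/4,1/2}$. Let $z$ be the point with $d(z)=t/3$ on a minimal geodesic from $x_i$ to $z'$. By \eqref{gradient}, the integral of $w$ from $z$ to $z'$ is at most $C(\rho/t+\epsilon+\kappa)$, which tends to zero. Thus $|\sigma(z)|\ge1/2$ for large $i$.

Let $\lambda\in U(1)$ be the holonomy of a loop in $A_{t/4,t/2}$. By Lemma \ref{loops} at scale $t$, we have $\lambda^m=1$ for some $m$ independent of $i$. Moreover, $\lambda$ is the holonomy of a loop in $A_{t/8,t}$, based at $z$, of length at most $Ct$. Integrating \eqref{gradient} along this loop gives
$$|\lambda-1|\,|\sigma(z)|\le C\big(\rho/t+t\epsilon+t\kappa\big)\to0 .$$
Therefore $\lambda=1$ for large $i$.
\end{proof}

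\begin{prop}\label{descent}
Let $(x_i,s_i)$ and $(x_i,t_i)$ be conical sequences with $t_i\ll s_i$. Suppose that $(x_i,s_i)$ has simply connected type and that $q(B_{s_i})=0$. Then $B_{t_i}$ is contractible in $B_{2t_i}$ for large $i$.
\end{prop}

\begin{proof}
Rescale so that $s_i=1$. By Lemma \ref{duality}(a) and a diagonal argument, there are $\epsilon_i\to0$ with $t_i\ll\epsilon_i$ such that $B_{\epsilon_i/2}$ is contractible in $B_{\epsilon_i}$. By Lemma \ref{duality}(b) at scale $t_i$, it suffices to show that $H_1(B_{at_i})\to H_1(B_{bt_i})$ vanishes for fixed $a<b$ and large $i$. Replacing $t_i$ by $bt_i$, we may take $b=1$.

By Lemma \ref{loops}(3), there are $\rho_i'\ll t_i$ such that every class in the image is represented by a loop $\gamma$ in $B_{\rho_i'}$. Choose $\rho_i'\ll\rho_i\ll t_i$. By \eqref{count}, the loops at $x_i$ of length at most $3\rho_i'$ generate a subgroup of $\pi_1(B_{\rho_i})$ with at most $N$ elements. Indeed, otherwise there would be $N+1$ elements of word length at most $N$. Hence $[\gamma]$ is a torsion class in $H_1(B_{\rho_i})$. It is then the Bockstein of a class $\tau\in H_2(B_{\rho_i};\R/\Z)$, and it is enough to show that $\tau$ vanishes in $B_{t_i}$.

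Drop the index $i$, and use coefficients in $\R/\Z$. By Poincar\'e duality, $\tau$ corresponds to a class in $H^2_c(B_\rho)$, and hence determines a class $\tau^*\in H^2(B_1,B_1-\bar B_\rho)$. Since $\tau$ vanishes in $B_\epsilon$, the class $\tau^*$ vanishes in $H^2(B_1,B_1-\bar B_\epsilon)$. By the exact sequence of the triple, $\tau^*$ is the coboundary of a class
$$e\in H^1(B_1-\bar B_\rho)\quad\text{that vanishes on } B_1-\bar B_\epsilon.$$
This class is the holonomy of a flat Hermitian line bundle. By Lemma \ref{flat}, it vanishes on $A_{t/4,t/2}$. The image of $\tau^*$ in $H^2(B_{t/2},A_{t/4,t/2})$ is the coboundary of the restriction of $e$ to that annulus, so it is zero. Thus the dual of $\tau$ vanishes in $H^2_c(B_{t/2})$, and $\tau$ vanishes in $B_{t/2}$.
\end{proof}

\begin{thm}\label{annulus}
There are $\delta_1>0$ and $C$, depending only on $v$, with the following property. Suppose that $(x,r)$ is $\delta_1$-conical and that $q(A_{r/100,100r}(x))=0$. Then $B_t(z)$ is contractible in $B_{Ct}(z)$ for all $z\in A_{r/50,50r}(x)$ and all $t\le\delta_1r$.
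\end{thm}

\begin{proof}
Otherwise there are a conical sequence $(x_i,r_i)$, points $z_i\in A_{r_i/50,50r_i}(x_i)$, scales $t_i\ll r_i$ and constants $C_i\to\infty$ for which the conclusion fails. Normalize so that $M_i\in\cN$ and $r_i\to0$. At scale $r_i$, the points $z_i$ subconverge to a point $z\ne o$ of the limit cone, and $\Gamma_z$ is trivial.

Choose $t_i\ll s_i\ll r_i$ with $s_i/r_i\to0$ so slowly that $(s_i^{-1}M_i,z_i)$ converges to a tangent cone at $z$. Then $(z_i,s_i)$ is conical of simply connected type, and $q(B_{s_i}(z_i))=0$. By Lemma \ref{conical}(1), there is a conical sequence $(z_i,t_i')$ with $t_i\le t_i'\ll\min\{s_i,C_it_i\}$. By Proposition \ref{descent}, the ball $B_{t_i'}(z_i)$ is contractible in $B_{2t_i'}(z_i)$. This is a contradiction.
\end{proof}

\section{Topology of the limit spaces}\label{sec_limit}

\begin{lem}\label{prepare}
Let $M_i\to X$ with $M_i\in\cN(b)$. After passing to a subsequence, the following holds for every $y\in X$ and $\Lambda\ge100$. For each sufficiently small $r>0$ and all large $i$, the pair $(y_i,r)$ is $\Lambda^{-1}$-conical and $q(A_{r/\Lambda,\Lambda r}(y_i))=0$.
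\end{lem}

\begin{proof}
The first assertion holds because tangent cones are cones. Consider the countable family of open sets $U\subset X$ of diameter less than $r_0/2$ that are finite unions of balls with rational radii and with centers in a fixed countable dense set. Define $U_i\subset M_i$ by the same radii and by centers converging to the given ones. Since $q(U_i)\le b$, we can pass to a subsequence along which $q(U_i)$ is eventually constant for every $U$.

Suppose that the second assertion fails for a sequence of radii $r_k\to0$, each for infinitely many $i$. After thinning this sequence, we can enclose the closed annuli about $y$ in sets $U^k$ of the family with disjoint closures. Then $q(U^k_i)\ge1$ for each $k$ and all large $i$. This contradicts $M_i\in\cN(b)$.
\end{proof}

We call a sequence as in Lemma \ref{prepare} \textit{prepared}. A point $y\in X$ is \textit{clean} if there are $r,C>0$ such that, for all large $i$, the ball $B_t(z)$ is contractible in $B_{Ct}(z)$ whenever $z\in B_r(y_i)$ and $t\le r$. Let $F$ be the set of points that are not clean. For a prepared sequence, Theorem \ref{annulus} shows that every point of $X$ has a punctured neighborhood consisting of clean points. Hence $F$ is closed and discrete. Theorem B is therefore a special case of the next result.

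\begin{thm}\label{limit}
Let $M_i\to X$ be a prepared sequence in $\cN(b)$. Then $X$ is an ANR, and $H_k(X,X-\{y\})\cong\widetilde H_{k-1}(Z_y)$ for all $y$ and $k$. The set $F_0=\{y\mid H_1(Z_y)\ne0\}$ is contained in $F$, and $(X-F_0)\times\R$ is a topological manifold.
\end{thm}

\begin{proof}
Fix $y\in X$, write $B_r=B_r(y)$ and $A_{a,b}=A_{a,b}(y)$, and put $U_r=B_r-\{y\}$. Let $r_j\to0$ be such that $(r_j^{-1}X,y)$ converges to a tangent cone $C(Z)$. By Theorem \ref{annulus} and Lemma \ref{transfer}(2), this sequence is uniformly $LC^k$ over $C(Z)-\{o\}$ for every $k$. So we can transfer radial homotopies of the cone to $X$, as in Lemma \ref{loops}(3). For maps $f$ from finite complexes of any given dimension, we obtain the following for all small $r$.

\smallskip
\noindent(a) A map into $B_r$ is homotopic in $B_{2r}$ to a map into $B_{r/2}$.\\
(b) A map into $X-B_{r/2}$ is homotopic to a map into $X-B_r$. The homotopy is stationary on $f^{-1}(X-B_{2r})$, and its other tracks lie in $A_{r/4,4r}$.\\
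(c) There are maps $\alpha:Z_y\to A_{2r,4r}$ and $\beta:A_{r/2,8r}\to Z_y$ with $\beta\alpha\simeq\mathrm{id}$, such that every map $f$ into $A_{r/2,4r}$ is homotopic to $\alpha\beta f$ in $U_{8r}$.
\smallskip

Apply (a) at the scales $r,r/2,r/4,\dots$ and concatenate the homotopies. Their images shrink to $y$, so every map into $B_r$ is null-homotopic in $B_{2r}$. Thus $X$ is $LC^k$ for all $k$. Being finite dimensional, it is an ANR, and in particular locally contractible.

Next apply (b) at finitely many increasing scales, ending with $r$. This pushes a cycle in $U_{4r}$ into $A_{r/2,4r}$. It also pushes a chain in $U_{8r}$ into $A_{r/2,8r}$ without moving the part that lies in $A_{2r,8r}$. Together with (c), this shows that $\alpha_*$ maps $\widetilde H_{k-1}(Z_y)$ isomorphically onto the image of
\begin{equation}\label{punctured}
\widetilde H_{k-1}(U_{4r})\to\widetilde H_{k-1}(U_{8r}).
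\end{equation}
The inclusions $B_{4r}\subset B_{8r}\subset B_{16r}$ are trivial on reduced homology in the relevant degrees. So excision and the exact sequences of the pairs $(B_R,U_R)$ identify $H_k(X,X-\{y\})$ with the image of \eqref{punctured}. This gives the formula for local homology.

Suppose that $y$ is clean, with constant $C\ge 2$. Fix a small $r$ and a large $i$. Given a loop in $Z_y$, let $\gamma$ be a corresponding loop in $A_{r,2r}(y_i)$. It bounds a chain in $B=B_{2Cr}(y_i)$, which defines a class in
$$H_2(B,B-\bar B_r(y_i))\cong\check H^2(\bar B_r(y_i)).$$
This class vanishes on restriction to $\bar B_{r/2C}(y_i)$, because $B_{r/C}(y_i)$ is contractible in $B_r(y_i)$. Hence $\gamma$ bounds in $A_{r/2C,2Cr}(y_i)$. Transferring this homology to the cone shows that the given loop is null-homologous in $Z_y$. Thus $F_0\subset F$.

It follows that $Y=X-F_0$ is an ANR homology $4$-manifold. By (R1), every path in $Y$ can be approximated by a path in the open set of manifold points. By general position there, any path and any singular disk in $Y$ can be approximated by disjoint ones. This implies that $Y\times\R$ has the disjoint disks property \cite[Section 26]{Da}. Since $Y\times\R$ is a connected ANR homology $5$-manifold containing a manifold point, it has a resolution \cite{Q2}. By Edwards' theorem \cite[Section 24]{Da}, a resolvable ANR homology manifold of dimension at least five with the disjoint disks property is a manifold.
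\end{proof}

\section{Necks are products}\label{sec_neck}

We identify $C(Z)-\{o\}$ with $Z\times(0,\infty)$.

\begin{defn}
Let $\epsilon\le1/100$. An \textit{$\epsilon$-collar} at $(x,r)$ consists of a space $Z\in\cZ$ and a pointed $\epsilon$-Gromov--Hausdorff approximation $h$ from $B_{20}(o)\subset C(Z)$ to $r^{-1}B_{20r}(x)$ whose restriction to $Z\times[1/8,8]$ is a topological embedding.
\end{defn}

The image of $Z\times(1/8,8)$ is open, and its frontier lies near the spheres of radii $r/8$ and $8r$. Every point of $A_{r/4,4r}(x)$ is joined to this image by a short geodesic missing the frontier, so it belongs to the image. Therefore
$$W_h=B_{r/2}(x)\cup h(Z\times[1/8,1])$$
is a compact topological manifold with boundary $h(Z\times\{1\})$, and $W_h\subset B_{2r}(x)$.

\begin{lem}\label{product}
There is $\epsilon_0>0$ with the following property. Let $h$ and $h'$ be $\epsilon_0$-collars at $(x,r)$ and $(x,\lambda r)$, where $1\le\lambda\le2$. Then $W_h$ and $W_{h'}$ are homeomorphic. If $\lambda=2$, then $W_{h'}-\mathrm{int}\,W_h$ is homeomorphic to $\partial W_h\times[0,1]$.
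\end{lem}

\begin{proof}
Suppose that this fails for $\epsilon_j$-collars $h_j,h_j'$ with $\epsilon_j\to0$ and $\lambda_j\to\lambda$. Normalize $r=1$, and reparametrize $h_j'$ by the dilation with factor $\lambda_j$. After passing to a subsequence, the two model cones converge to isometric cones, which we identify with $C(Z)$. By (R2), we may regard $h_j$ and $h_j'$ as embeddings of annuli of this fixed cone, both converging to the identity.

Then $h_j^{-1}h_j'$ is defined on $Z\times[0.8\lambda,1.2\lambda]$ and converges uniformly to the inclusion. By the deformation theorem of Edwards and Kirby \cite{EK}, for large $j$ there is a homeomorphism of $C(Z)$, supported in $Z\times(0.9\lambda,1.1\lambda)$, that agrees with $h_j^{-1}h_j'$ on $Z\times\{\lambda_j\}$. Conjugating by $h_j$ gives a homeomorphism of the manifold that carries $W_{h_j}\cup h_j(Z\times[1,\lambda_j])$ onto $W_{h_j'}$. If $\lambda_j=2$, it fixes $W_{h_j}$. So both conclusions hold for large $j$, a contradiction.
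\end{proof}

\begin{lem}\label{collar}
There is $\delta\in(0,\min\{\delta_0,\delta_1\})$ such that, if $(x,r)$ is $\delta$-conical and $q(A_{r/100,100r}(x))=0$, then there is an $(\epsilon_0/3)$-collar at $(x,r)$.
\end{lem}

\begin{proof}
Consider a conical sequence on whose annuli $q$ vanishes. By Theorem \ref{annulus}, the rescaled manifolds are uniformly $LC^k$ over $Y=Z\times(1/50,50)$ for every $k$. Lemma \ref{transfer}(2) provides $o(1)$-equivalences to $Y$ over a neighborhood of $K=Z\times[1/8,8]$. Since $Y$ is a manifold, Theorem \ref{stability} applies with $V=Y$ and $f=\mathrm{id}$. It gives collars with errors tending to zero. The lemma follows by contradiction.
\end{proof}

We fix this $\delta$, and call a pair $(x,r)$ \textit{regular} if it satisfies the hypotheses of Lemma \ref{collar}. For a regular pair, let $W(x,r)=W_h$, where $h$ is any $\epsilon_0$-collar. By Lemma \ref{product}, its homeomorphism type does not depend on $h$. Moreover, $W(x,r)\cong W(x,r')$ if $r$ and $r'$ are joined by a finite chain of regular scales with consecutive ratios at most $2$. The number of scales in the chain is irrelevant. Finally, an $(\epsilon_0/3)$-collar at $(x,r)$ gives an $\epsilon_0$-collar at $(x',r)$ when $d(x,x')/r$ is small, so a small change of center does not change the homeomorphism type.

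\section{Proof of the finiteness theorem}\label{sec_finite}

Let $M_i\to X$ be a prepared sequence in $\cN(b)$, and let $y\in X$. For each small $r$, the pair $(y_i,r)$ is regular for all large $i$. Put $W_i(y)=W(y_i,r)$. Two small values of $r$ give homeomorphic manifolds for all large $i$. We call $y$ \textit{finite} if every subsequence has a further subsequence along which the $W_i(y)$ are all homeomorphic.

\begin{lem}\label{glue}
Let $M_i\to X$ be prepared. Consider one of the following situations:\\
(a) $X$ is compact, $P_i=M_i$, and every point of $F$ is finite;\\
(b) $(x_i,R)$ is regular for all $i$, $P_i=W(x_i,R)$, and every point of $F\cap B_R(x)$ is finite.\\
Then the $P_i$ are all homeomorphic along a subsequence.
\end{lem}

\begin{proof}
Let $y^1,\dots,y^l$ be the finitely many points of $F$ in question. In case (b), Theorem \ref{annulus} shows that $A_{R/50,50R}(x)$ consists of clean points, so the $y^j$ lie in $\bar B_{R/50}(x)$. Choose $r$ so small that the pairs $(y^j_i,r)$ are regular for large $i$, and that the balls $B_{100r}(y^j)$ are disjoint and, in case (b), lie in $B_{R/10}(x)$. Pass to a subsequence along which the homeomorphism type of each $W(y^j_i,r)$ is constant.

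Let $K$ be obtained by removing the balls $B_{r/10}(y^j)$ from $X$ in case (a), or from $\bar B_{10R}(x)$ in case (b). It is a compact subset of $Y=X-F$, and $Y\times\R$ is a manifold by Theorem \ref{limit}. By Lemma \ref{transfer}(2) and Theorem \ref{stability}, for a fixed large $i_0$ and all $i\ge i_0$, the part of $M_{i_0}$ over $K$ has an embedding $g_i$ into $M_i$. We may assume that $g_i$ moves points by much less than $\epsilon_0r$.

In $M_{i_0}$ choose $(\epsilon_0/3)$-collars at the pairs $(y^j_{i_0},r)$, and also at $(x_{i_0},R)$ in case (b). Their compositions with $g_i$ are $\epsilon_0$-collars in $M_i$. Use these collars to define $P_i$ and the $W(y^j_i,r)$, and put
$$Q_i=P_i-\bigcup_j\mathrm{int}\,W(y^j_i,r).$$
The map $g_i$ identifies the collars in $M_{i_0}$ with those in $M_i$. Outside the collars it moves points very little, so it maps $Q_{i_0}$ into $Q_i$. It is also onto $Q_i$. Indeed, a point of $Q_i$ outside the collars is joined to the image by a short geodesic that misses the boundary of the image.

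Hence $P_i$ is obtained from the fixed manifold $Q_{i_0}$ by attaching $l$ fixed manifolds along boundary components. The result depends only on the isotopy classes of the attaching homeomorphisms. Since spherical space forms have finite mapping class groups \cite{Mc}, there are finitely many possibilities.
\end{proof}

\begin{prop}\label{finite}
For every prepared sequence $M_i\to X$ in $\cN(b)$, every point $y\in X$ is finite.
\end{prop}

\begin{proof}
Suppose first that $\Gamma_y$ is trivial. Fix a small $r$. By Lemma \ref{short}, there is $s=2^{-j}r$ such that, for large $i$, loops in $B_{2s}(y_i)$ are contractible in $B_{r/2}(y_i)$. The inclusion $W(y_i,s)\subset W(y_i,r)$ is then trivial on $\pi_1$. It is also a homotopy equivalence, by Lemma \ref{product}. So $W_i(y)$ is simply connected, and its boundary is $S^3$. Its intersection form is unimodular, of rank at most $b$. There are finitely many such forms, so by Freedman's classification and the annulus theorem \cite{FQ} there are finitely many such manifolds.

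For the general case, take $\gamma$ from Lemma \ref{conical}(3). Choose $\eta<\gamma/2$ so that Lemma \ref{conical}(1) holds for our fixed $\delta$. Let $S(\theta,m)$ be the following statement about all prepared sequences in $\cN(b)$:

\smallskip
\textit{If $\omega(y)\ge\theta$, and $q(B_r(y_i))\le m$ for some $r>0$ and all large $i$, then $y$ is finite.}
\smallskip

\noindent It is vacuous if $\theta>1$ or $m=-1$. So it suffices to deduce $S(\theta,m)$ from $S(\theta+\eta,b)$ and $S(\theta,m-1)$. Let $y$ satisfy the hypotheses of $S(\theta,m)$, and put $\omega=\omega(y)$. We may assume that $\Gamma_y$ is nontrivial, and we pass to subsequences freely.

\smallskip
\textit{Choice of a center.} By Lemma \ref{prepare} and a diagonal argument, choose $r_i\to0$ so slowly that the following hold. The sequence $(r_i^{-1}M_i,y_i)$ converges to a tangent cone at $y$. For each $\Lambda$, we have $q(A_{r_i/\Lambda,\Lambda r_i}(y_i))=0$ for large $i$. Finally, $W(y_i,r_i)\cong W_i(y)$.

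Then $\Theta(y_i,ar_i)\to\omega$ for each $a>0$. Lemma \ref{conical}(3) gives $\omega+\gamma\le1$, so $\omega+\eta<1$. Since $M_i$ is smooth, there is a least $s_i>0$ such that
$$\Theta(z_i,s_i)\le\omega+\eta\quad\text{for some } z_i\in\bar B_{r_i}(y_i).$$
By minimality,
\begin{equation}\label{minimal}
\Theta(z,s_i)\ge\omega+\eta\quad\text{for all } z\in\bar B_{r_i}(y_i).
\end{equation}
Testing with $y_i$ shows that $s_i\ll r_i$. We also have $d(z_i,y_i)\ll r_i$. Otherwise Lemma \ref{conical}(3) would give $\Theta(z_i,s_i)\ge\omega+\gamma-o(1)$ along a subsequence.

For large $i$ and $s_i/\eta\le t\le r_i$, we have $\Theta(z_i,\eta t)\le\omega+\eta$ and $\Theta(z_i,t/\eta)\ge\omega-\eta$. By Lemma \ref{conical}(1) and (2), all these pairs $(z_i,t)$ are $\delta$-conical of type $Z_y$.

\smallskip
\textit{Choice of a scale.} Let $t_i$ be the infimum of those $t\ge s_i/\eta$ for which $(z_i,t')$ is regular for all $t'\in[t,r_i]$. By the choice of $r_i$, we have $t_i\ll r_i$. By Section \ref{sec_neck},
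$$W_i(y)\cong W(y_i,r_i)\cong W(z_i,r_i)\cong W(z_i,2t_i).$$
Pass to a prepared subsequence $(t_i^{-1}M_i,z_i)\to(X',z')$. By Lemma \ref{glue}(b) with $R=2$, it suffices to show that every point $y'\in B_2(z')$ is finite. Below, $\Theta$ and all radii refer to the original metrics.

\smallskip
\textit{Case 1: $t_i/s_i$ is bounded.} By \eqref{minimal}, volume convergence and monotonicity, every point of $X'$ has density at least $\omega+\eta$. So $S(\theta+\eta,b)$ applies.

\smallskip
\textit{Case 2: $s_i\ll t_i$.} If $y'\ne z'$, then $d_i=d(y_i',z_i)$ lies in $[s_i/\eta,r_i]$ for large $i$, and $d_i/t_i$ has a positive limit. By Lemma \ref{conical}(3),
$$\Theta(y_i',\gamma d_i)\ge\Theta(z_i,d_i)+\gamma\ge\omega+\gamma-o(1).$$
Thus $\omega(y')\ge\theta+\eta$, and $S(\theta+\eta,b)$ applies again.

It remains to treat $z'$. Its density is at least $\lim\Theta(z_i,r_i)=\omega\ge\theta$. By the definition of $t_i$, some scale in $[t_i/2,t_i]$ is not regular at $z_i$. That scale is $\delta$-conical, so
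$$q(A_{t_i/200,100t_i}(z_i))\ge1.$$
This annulus is disjoint from $B_{t_i/200}(z_i)$, and both lie in $B_r(y_i)$ for large $i$. Hence $q(B_{t_i/200}(z_i))\le m-1$, and $S(\theta,m-1)$ applies to $z'$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that there is a sequence of pairwise non-homeomorphic manifolds satisfying the bounds. As noted in Section \ref{sec_pre}, they lie in $\cN(b')$ for some $b'$, after changing $v$. Pass to a prepared subsequence converging to a compact space $X$. By Proposition \ref{finite} and Lemma \ref{glue}(a), infinitely many of them are homeomorphic. This is a contradiction.
\end{proof}

\section{Open manifolds with Euclidean volume growth}\label{sec_open}

\begin{proof}[Proof of Theorem C]
The interior of a compact manifold has finite Betti numbers. Conversely, suppose that $b_2(M)\le b$. By relative volume comparison, every rescaling of $M$ belongs to $\cN$. By (R3), $M$ is therefore orientable, and its rescalings belong to $\cN(b)$.

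The asymptotic cones of $M$ are metric cones \cite{CC1}, so $(p,r)$ is $\delta$-conical for all large $r$. At most $b$ disjoint annuli have $q>0$. Hence there is $R$ such that $(p,r)$ is regular for every $r\ge R$. The compact manifolds $W(p,2^jR)$, for $j\ge0$, exhaust $M$. By Lemma \ref{product}, the region between consecutive ones is a product. Thus $M$ is homeomorphic to $W(p,R)$ with an open collar attached to its boundary, and this boundary is a spherical space form.

Finally, let $(M_i,p_i)$ be a sequence of such manifolds with the same $v$ and $b$. Rescale $M_i$ so that $(p_i,r)$ is regular for all $r\ge1/i$, and pass to a prepared subsequence converging to $(X,p)$. For large $i$, the manifold $M_i$ is homeomorphic to the interior of $W_i(p)$. By Proposition \ref{finite}, infinitely many of the $M_i$ are homeomorphic. Hence only finitely many homeomorphism types occur.
\end{proof}

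\begin{thebibliography}{GPW}

\bibitem[AY]{AY} J. An and S. Yoon, \textit{Contractible 4-manifolds with nonnegative Ricci curvature and Euclidean volume growth}, arXiv:2611.32112.

\bibitem[An]{An} M. T. Anderson, \textit{Short geodesics and gravitational instantons}, J. Differential Geom. 31 (1990).

\bibitem[BBP]{BBP} C. Brena, E. Bru\`e and A. Pigati, \textit{Lower Ricci curvature bounds and the orientability of spaces}, arXiv:2412.19288.

\bibitem[BDK]{BDK} J. Brookman, J. F. Davis and Q. Khan, \textit{Manifolds homotopy equivalent to $P^n\#P^n$}, Math. Ann. 338 (2007).

\bibitem[BPS]{BPS} E. Bru\`e, A. Pigati and D. Semola, \textit{Topological regularity and stability of noncollapsed spaces with Ricci curvature bounded below}, Duke Math. J.; arXiv:2405.03839.

\bibitem[CF]{CF} T. A. Chapman and S. Ferry, \textit{Approximating homotopy equivalences by homeomorphisms}, Amer. J. Math. 101 (1979).

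\bibitem[CC1]{CC1} J. Cheeger and T. H. Colding, \textit{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem[CC2]{CC2} J. Cheeger and T. H. Colding, \textit{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem[CC3]{CC3} J. Cheeger and T. H. Colding, \textit{On the structure of spaces with Ricci curvature bounded below. II}, J. Differential Geom. 54 (2000).

\bibitem[CN]{CN} J. Cheeger and A. Naber, \textit{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem[Da]{Da} R. J. Daverman, \textit{Decompositions of manifolds}, Academic Press, 1986.

\bibitem[DV]{DV} R. J. Daverman and G. A. Venema, \textit{Embeddings in manifolds}, Amer. Math. Soc., 2009.

\bibitem[EK]{EK} R. D. Edwards and R. C. Kirby, \textit{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

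\bibitem[FW]{FW} S. Ferry and S. Weinberger, \textit{Curvature, tangentiality, and controlled topology}, Invent. Math. 105 (1991).

\bibitem[FQ]{FQ} M. H. Freedman and F. Quinn, \textit{Topology of 4-manifolds}, Princeton Univ. Press, 1990.

\bibitem[FY]{FY} K. Fukaya and T. Yamaguchi, \textit{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992).

\bibitem[GPW]{GPW} K. Grove, P. Petersen and J.-Y. Wu, \textit{Geometric finiteness theorems via controlled topology}, Invent. Math. 99 (1990); erratum, 104 (1991).

\bibitem[HH]{HH} H. Huang and X.-T. Huang, \textit{Nonnegative Ricci curvature, Euclidean volume growth, and the fundamental groups of open 4-manifolds}, arXiv:2502.03259.

\bibitem[JW]{JW} W. Jiang and G. Wei, \textit{Finite diffeomorphism theorem for manifolds with lower Ricci curvature and bounded energy}, arXiv:2405.07390.

\bibitem[Li]{Li} P. Li, \textit{Geometric analysis}, Cambridge Univ. Press, 2012.

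\bibitem[Mc]{Mc} D. McCullough, \textit{Isometries of elliptic 3-manifolds}, J. London Math. Soc. 65 (2002).

\bibitem[Men]{Men} X. Menguy, \textit{Noncollapsing examples with positive Ricci curvature and infinite topological type}, Geom. Funct. Anal. 10 (2000).

\bibitem[MW]{MW} A. Mondino and G. Wei, \textit{On the universal cover and the fundamental group of an $RCD^*(K,N)$-space}, J. Reine Angew. Math. 753 (2019).

\bibitem[Ot]{Ot} Y. Otsu, \textit{On manifolds of positive Ricci curvature with large diameter}, Math. Z. 206 (1991).

\bibitem[PW]{PW} J. Pan and G. Wei, \textit{Semi-local simple connectedness of non-collapsing Ricci limit spaces}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Per1]{Per1} G. Perelman, \textit{Alexandrov spaces with curvatures bounded from below II}, preprint, 1991.

\bibitem[Per2]{Per2} G. Perelman, \textit{Manifolds of positive Ricci curvature with almost maximal volume}, J. Amer. Math. Soc. 7 (1994).

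\bibitem[Per3]{Per3} G. Perelman, \textit{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison geometry, MSRI Publ. 30, 1997.

\bibitem[Pet]{Pet} P. Petersen, \textit{A finiteness theorem for metric spaces}, J. Differential Geom. 31 (1990).

\bibitem[Q1]{Q1} F. Quinn, \textit{Ends of maps. III. Dimensions 4 and 5}, J. Differential Geom. 17 (1982).

\bibitem[Q2]{Q2} F. Quinn, \textit{An obstruction to the resolution of homology manifolds}, Michigan Math. J. 34 (1987).

\bibitem[ST]{ST} M. Simon and P. M. Topping, \textit{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. 25 (2021).

\bibitem[SW]{SW} C. Sormani and G. Wei, \textit{Hausdorff convergence and universal covers}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem[Wa]{Wa} J. Wang, \textit{Ricci limit spaces are semi-locally simply connected}, J. Differential Geom. 128 (2024).

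\bibitem[Wo]{Wo} J. A. Wolf, \textit{Spaces of constant curvature}, 6th ed., AMS Chelsea, 2011.

\bibitem[Zh]{Zh} S.-H. Zhu, \textit{A finiteness theorem for Ricci curvature in dimension three}, J. Differential Geom. 37 (1993).

\end{thebibliography}

\end{document}
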